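# Reconstruction for spin glasses on nonamenable graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Place an Ising spin on each vertex of a graph and an independent random coupling on each edge. The reconstruction problem asks whether distant spins carry information about a given one. For spin glasses it is understood on trees and on sparse random graphs, which have few short loops. Here we allow arbitrary loops.

We prove that the Edwards–Anderson model has a phase transition on every nonamenable Cayley graph. If the graph is sofic, as hyperbolic lattices are, there is a continuum of pure states below an explicit temperature. When the finite quotients are expanders, a continuum already arises from periodic boundary conditions.

For finite graphs of bounded degree, reconstruction is solvable at low temperature on every sequence that is not hyperfinite. On every locally tree-like sequence, the graph and tree problems coincide at all temperatures.

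## 1 Introduction and outline

Let $G=(V,E)$ be a finite graph, $J=\{J_e\}_{e\in E}$ iid real couplings, and $\beta>0$. For $e=(ij)$ write $x_e=x_ix_j$. The spins $X\in\{\pm1\}^V$ have law

$$\mu(x)=\frac1Z\exp\Big\{\beta\sum_{e\in E}J_ex_e\Big\}.\tag{1}$$

With standard Gaussian couplings this is the Edwards–Anderson (EA) model [EA75]. We write $\langle\cdot\rangle$ for the average under (1), and $\mathbb E$ for expectation over the remaining randomness.

For finite $\Lambda\subseteq V$, let $\gamma_\Lambda$ be the conditional law of the spins given those outside $\Lambda$. It involves only the edges meeting $\Lambda$, so it is also defined on infinite graphs. Let $\mathsf B(i,t)$ be the ball of radius $t$ around $i$. The best estimate of $X_i$ from the spins outside this ball is

$$m_{i,t}=\gamma_{\mathsf B(i,t)}X_i .$$

**Definition 1.1.** For graphs $G_N$ on $N$ vertices, let $q_N(t)=N^{-1}\sum_i\mathbb E\langle m_{i,t}^2\rangle$. Reconstruction is *solvable* if $\lim_{t\to\infty}\limsup_{N\to\infty}q_N(t)>0$.

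This is the notion of Gerschenfeld and Montanari [GM07], with their "positive probability" taken uniformly in $t$. They located the threshold for the spin glass on Poisson random graphs. Their proof cuts out a tree-like neighborhood of a vertex and uses the randomness of the remaining graph to decouple its boundary. On a fixed graph with short frustrated loops neither step is available. The usual lattice tools do not apply either: the signs of the couplings destroy correlation inequalities, and there is no known ground state around which to draw contours.

We show that nonamenability can replace the tree structure. The argument has three parts.

First, at low temperature, continuous couplings almost freeze each edge variable $X_e$. Hence the overlap $Q_i=X^{(1)}_iX^{(2)}_i$ of two replicas is nearly constant along edges.

Second, if distant spins carry no information, then $Q$ is close to a field with finite-range correlations. On a nonamenable graph such a field cannot be nearly constant along edges. This forces reconstruction.

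Third, to obtain many pure states we need a Gibbs measure with frozen pure states whose independent samples have zero overlap. We construct one by maximizing the free energy over local algorithms. Locality gives zero overlap. Optimality against small changes of the couplings gives freezing.

### 1.1 Applications and related work

**Short-range spin glasses.** Two basic questions about the EA model are whether it has a low temperature phase, and whether that phase has one flip-related pair of pure states or infinitely many. On $\mathbb Z^d$ both are long-standing open problems; see Newman and Stein [NS03]. We answer both on nonamenable sofic graphs. Our method says nothing about $\mathbb Z^d$.

**Nonamenable graphs.** For ferromagnets, nonamenability is known to enrich the phase diagram [JS99], and hyperbolic lattices carry uncountably many pure states [SS90]. Glassy order has also been derived from the expansion of parity-check codes [PSB+25]. These arguments start from explicit ground states.

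**Local algorithms.** The bound on correlations of factors of iid by the spectral radius is known [LN11, BSV15]; Lemma 2.3 is the form we need. Shriver [Sh23] used free energy on finite approximations to show that Glauber dynamics on sofic groups approaches Gibbs measures. Lemma 3.4 adds to that idea a variation of the couplings, in the spirit of stochastic stability [AC98].

### 1.2 Previous results

On a tree, the signs of the couplings can be removed by a change of variables. The spin glass phase is then well understood [CCST86], as are the reconstruction threshold [BRZ95, EKPS00], the decomposition of the free state at low temperature [GMRS20], and the number of ground states [Ba19].

On random graphs, the equivalence of graph and tree reconstruction in [GM07] used the overlap bound of [GT04]. It was extended to large classes of models in [MRT11, CEJ18, CEJKK18, CKM20]. Montanari and Ren [MR26] recently computed the free energy of spin glasses on deterministic graphs of large girth, under a spectral condition that restricts the temperature.

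On any graph of bounded degree, the Gibbs measure is unique at high temperature [Ne97]. Disorder chaos holds on general graphs at zero temperature [Ch23] and at positive temperature [CKS24]. We know of no earlier proof of a positive-temperature spin glass phase, with symmetric couplings, on a general class of graphs with short loops.

### 1.3 Basic definitions

All graphs have degrees at most a constant $\Delta$.

Except in Theorem 1.6, an infinite graph $G$ is connected and $d$-regular. It comes with a root $r$ and a vertex-transitive group $\Gamma$ of automorphisms, and *invariant* means $\Gamma$-invariant. The graph is *unimodular* if it satisfies the mass transport principle

$$\sum_jF(r,j)=\sum_jF(j,r)\quad\text{for every invariant }F\ge0.\tag{2}$$

This holds when $\Gamma$ has finite vertex stabilizers, and in particular for Cayley graphs.

The graph is *sofic* if there are finite graphs $G_N$ in which, for each $t$, a fraction $1-o(1)$ of the $t$-balls are isomorphic to $\mathsf B(r,t)$. It is then unimodular with $\Gamma=\mathrm{Aut}(G)$ [AL07]. Examples are the regular tessellations of the hyperbolic plane and the Cayley graphs of all finitely generated linear groups.

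Let $P$ be the transition operator of simple random walk, and $\rho$ its norm on $\ell^2(V)$. The graph is *nonamenable* if $\rho<1$.

A *Gibbs measure* is a law on spins that is preserved by every $\gamma_\Lambda$. A *pure state* is an extremal Gibbs measure. We use the following standard facts [Ge11, Ch. 7]. If $X$ is drawn from a Gibbs measure, then $\gamma_{\mathsf B(i,t)}$ evaluated at $X$ converges almost surely, as $t\to\infty$, to a pure state $\alpha$. This state does not depend on $i$, and it is the conditional law of $X$ given the tail $\sigma$-field. The law of $\alpha$ is the extremal decomposition of the measure.

An *invariant state* is an invariant law $\mathbb P$ of $(J,X)$ under which $J$ has the prescribed iid law, and the conditional law $\mu_J$ of $X$ given $J$ is almost surely Gibbs. Let $w_J$ be the extremal decomposition of $\mu_J$. We set

$$q(\mathbb P)=\mathbb E\,\alpha(X_r)^2,\qquad v(\mathbb P)=\frac1d\sum_{e\ni r}\mathbb E\big[1-\alpha(X_e)^2\big].$$

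The EA order parameter $q(\mathbb P)$ equals $\lim_t\mathbb E\,m_{r,t}^2$. So it is positive exactly when reconstruction is solvable in the state $\mathbb P$.

A *ground state* is a configuration for which no change of finitely many spins increases $\sum_eJ_ex_e$. Finally, define

$$u_d=\min\Big\{\sqrt{2/\pi},\ 2\sqrt{(\log2)/d}\Big\},\qquad \delta(\beta)=\sup_{\theta\in\mathbb R}\mathbb E\cosh^{-2}(\beta J_e+\theta).$$

### 1.4 Main results

Our main theorem concerns the EA model in infinite volume.

**Theorem 1.2.** *Let $G$ be nonamenable and sofic, let the couplings be standard Gaussian, and let*

$$\beta>\beta_G:=\frac{u_d}{1-\rho}.$$

*Then for almost every $J$ there is a continuum of pure states. More precisely, there is an invariant state with the following properties.*

1. *$q(\mathbb P)\ge1-\beta_G/\beta$.*
2. *For almost every $J$, the non-atomic part of $w_J$ has mass at least $1-\beta_G/\beta$.*
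3. *Let $\alpha,\alpha'$ be independent samples from $w_J$. On average over the edges at $r$,*
$$\mathbb E\,\alpha(X_e)\alpha'(X_e)\le\rho,\qquad \mathbb E\,\alpha(X_e)^2\ge1-u_d/\beta .$$

Since $1-u_d/\beta>\rho$, item 3 says that the states differ on a positive density of edges. They are incongruent in the terminology of [NS03]. When $\rho$ stays away from $1$, the bound $\beta_G$ has the mean-field order $d^{-1/2}$. We do not claim that it is sharp.

The state in Theorem 1.2 is not constructed as a limit of equilibrium measures. Under expansion, those limits have the same properties.

**Theorem 1.3.** *Let $G$ be nonamenable and let $\Gamma$ have finite vertex stabilizers. Let $G_N$ be quotients of $G$ by normal subgroups of finite index, with injectivity radius tending to infinity. Suppose that the second largest eigenvalue of simple random walk on $G_N$ is at most $\lambda<1$.*

*For standard Gaussian couplings and $\beta>\beta_G$, lift the law of $(J,X)$ under (1) from $G_N$ to $G$. Then every weak limit point is an invariant state satisfying items 1–3, with $\lambda$ in place of $\rho$ in item 3.*

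This applies, for instance, to $SL_3(\mathbb Z)$ and to cocompact arithmetic Fuchsian groups, with their congruence subgroups [Lu94]. Here $\mu_J$ is the barycenter of the periodic-boundary metastate of Aizenman and Wehr [AW90]. That metastate therefore cannot be carried by one pair of pure states, or by countably many. The theorem does not decide between the two many-state scenarios of [NS03], chaotic pairs and replica symmetry breaking.

The existence of a transition requires neither soficity nor Gaussian couplings.

**Theorem 1.4.** *Let $G$ be nonamenable and unimodular, and let the law of the couplings have no atoms.*

*(a) If $\delta(\beta)<1-\rho$, which holds for all large $\beta$, then almost surely the Gibbs measure is not unique.*

*(b) If $\mathbb E|J_e|<\infty$, then almost surely there is a continuum of ground states.*

For finite graphs no symmetry is needed. Let $c_N(M)$ be the least number of edges whose removal splits $G_N$ into components of size at most $M$. Put

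$$\kappa=\lim_{M\to\infty}\limsup_{N\to\infty}c_N(M)/N .$$

The sequence is *hyperfinite* if $\kappa=0$ [El12].

**Theorem 1.5.** *Reconstruction on $\{G_N\}$ is solvable whenever $\kappa>\Delta\sqrt{2\delta(\beta)}$. In particular, for couplings without atoms, it is solvable at all large $\beta$ on every sequence that is not hyperfinite.*

When the local limit is a tree, the answer is exact. On a tree, the *free measure* makes $X_r$ uniform and the $X_e$ independent with means $\tanh\beta J_e$. For a random rooted tree $T$, let $q_T(t)=\mathbb E\,m_{r,t}^2$ under this measure.

**Theorem 1.6.** *Let $G_N$ converge locally to a random rooted tree $T$, and let the couplings be symmetric with finite variance. For every $\beta$, reconstruction on $\{G_N\}$ is solvable if and only if $\lim_tq_T(t)>0$.*

For example, take $\pm1$ couplings on any $d$-regular graphs of diverging girth. By [BRZ95], reconstruction is solvable if and only if $(d-1)\tanh^2\beta>1$.

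## 2 Preliminaries

The first lemma collects standard facts about a single edge.

**Lemma 2.1.** *Consider the model (1) on a finite graph.*

*(a) For every edge, $\mathbb E[1-\langle X_e\rangle^2]\le\delta(\beta)$. If the couplings have no atoms, then $\delta(\beta)\to0$ as $\beta\to\infty$.*

*(b) For standard Gaussian couplings, $\beta\,\mathbb E[1-\langle X_e\rangle^2]=\mathbb E\,J_e\langle X_e\rangle$.*

*(c) For standard Gaussian couplings,*
$$\mathbb E\max_x\sum_eJ_ex_e\le\min\Big\{|E|\sqrt{2/\pi},\ \sqrt{2|V||E|\log2}\Big\}.$$
*When $|E|/|V|=d/2$, the right side equals $u_d|E|$.*

*Proof.* We have $\langle X_e\rangle=\tanh(\beta J_e+\theta_e)$, where $\tanh\theta_e$ is the mean of $X_e$ when $J_e$ is set to zero. Since $\theta_e$ is independent of $J_e$, the first claim of (a) follows. For the second, for every $\eta>0$,
$$\delta(\beta)\le\sup_y\mathbb P\{|J_e-y|\le\eta\}+\cosh^{-2}(\beta\eta).$$
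The supremum tends to zero with $\eta$ when there are no atoms.

Part (b) is Gaussian integration by parts. In (c), the first bound is $\mathbb E\sum_e|J_e|$. The second is the usual bound on the maximum of $2^{|V|}$ centered Gaussians of variance $|E|$. ∎

Given two replicas, set

$$Q_i=X_i^{(1)}X_i^{(2)},\qquad b_{i,t}=Q_i-m^{(1)}_{i,t}m^{(2)}_{i,t}.$$

**Lemma 2.2.** *If the replicas are independent samples of a Gibbs measure, then $b_{i,t}b_{j,t}$ has mean zero whenever $\mathrm{dist}(i,j)>2t+1$.*

*Proof.* Given both replicas outside $\mathsf B(i,t)$, the variable $b_{i,t}$ has mean zero. The variable $b_{j,t}$ depends only on spins in $\mathsf B(j,t+1)$, which is disjoint from $\mathsf B(i,t)$. ∎

For an invariant kernel $A$ on $V\times V$, put $\tau(A)=A(r,r)$. A kernel has *finite range* if it vanishes beyond some distance.

**Lemma 2.3.** *Let $G$ be unimodular. Let $A$ and $K$ be symmetric invariant kernels of finite range, with $K$ positive semidefinite. Then $\tau(AK)\le\|A\|\,\tau(K)$.*

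*Proof.* Apply (2) to the positive and negative parts of $F(i,j)=A(i,j)B(j,i)$. This gives $\tau(AB)=\tau(BA)$ for all invariant kernels of finite range. The identity extends to their limits in operator norm, which include $K^{1/2}$. Hence
$$\tau(AK)=\tau(K^{1/2}AK^{1/2})\le\|A\|\,\tau(K).\qquad∎$$

## 3 Proof of Theorem 1.2

Throughout this section $G$ is unimodular and nonamenable. We begin by showing that frozen edges force magnetized pure states.

**Proposition 3.1.** *Every invariant state satisfies*

$$q(\mathbb P)\ \ge\ \mathbb E\,\alpha(X_r)^4\ \ge\ 1-\frac{v(\mathbb P)}{1-\rho}.$$

*Proof.* The first inequality is trivial. For the second, draw $(J,\alpha)$ from $\mathbb P$, and then draw two independent replicas from the same pure state $\alpha$.

The kernel $(i,j)\mapsto\mathbb E\,b_{i,t}b_{j,t}$ is invariant and positive semidefinite. It has finite range by Lemma 2.2. Lemma 2.3 with $A=P$ gives

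$$\frac1d\sum_{j\sim r}\mathbb E\,b_{r,t}b_{j,t}\le\rho\,\mathbb E\,b_{r,t}^2 .$$

As $t\to\infty$, $b_{i,t}$ converges boundedly to $b_i=Q_i-\alpha(X_i)^2$. So the same inequality holds for $b$.

Put $M=\mathbb E\,\alpha(X_r)^4$. Since $b_i$ has mean zero given $(J,\alpha)$, we have $\mathbb E\,b_r^2=1-M$. For the same reason, and by Cauchy–Schwarz,

$$\mathbb E\,\alpha(X_rX_j)^2=\mathbb E\,Q_rQ_j=\mathbb E\,b_rb_j+\mathbb E\,\alpha(X_r)^2\alpha(X_j)^2\le\mathbb E\,b_rb_j+M .$$

Averaging over $j\sim r$ gives $1-v(\mathbb P)\le\rho(1-M)+M$, which is the claim. ∎

Let $L=(I+P)/2$. For any invariant law of $(J,X)$, with conditional law $\mu_J$, define the *overlap kernel*

$$K_{\mathbb P}(i,j)=\mathbb E\,\mu_J(X_iX_j)^2 .$$

We will establish, for some $\lambda<1$, the bound

$$\sum_jL^k(r,j)K_{\mathbb P}(r,j)\le\Big(\frac{1+\lambda}2\Big)^k\qquad\text{for all }k\ge1.\tag{3}$$

**Lemma 3.2.** *Assume (3), and draw two independent replicas from $\mu_J$. Then $\mathbb E[Q_r\mathbf 1_S]=0$ for every invariant event $S$.*

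*Proof.* We have $\mathbb E\,Q_iQ_j=K_{\mathbb P}(i,j)$. By invariance, $\mathbb E[Q_r\mathbf 1_S]=\mathbb E[(L^kQ)_r\mathbf 1_S]$. By (2),

$$\mathbb E\,(L^kQ)_r^2=\sum_{i,j}L^k(r,i)L^k(r,j)K_{\mathbb P}(i,j)=\sum_jL^{2k}(r,j)K_{\mathbb P}(r,j).$$

The right side tends to zero by (3). ∎

**Proposition 3.3.** *Let $\beta>\beta_G$. Suppose an invariant state satisfies (3) and $v(\mathbb P)\le u_d/\beta$. Then it satisfies items 1–3 of Theorem 1.2, with $\lambda$ in place of $\rho$ in item 3. In particular, almost surely there is a continuum of pure states.*

*Proof.* Item 1 follows from Proposition 3.1. Item 3 consists of the case $k=1$ of (3) and the assumed bound on $v$.

For item 2, apply Lemma 3.2 to the event $S$ that the two replicas determine the same pure state. This gives

$$0=\mathbb E[Q_r\mathbf 1_S]=\mathbb E\sum_{a\text{ atom of }w_J}w_J(\{a\})^2\,a(X_r)^2 .$$

So almost surely every atom has zero magnetization at $r$. The expected mass of the non-atomic part is therefore at least $q(\mathbb P)$. This mass is an invariant function of the iid field $J$, so it is almost surely constant.

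Finally, the pure states form a Borel subset of a Polish space. Since this set carries a nonzero non-atomic measure, it has the cardinality of the continuum. ∎

It remains to construct a state satisfying both hypotheses. A *local rule* assigns a spin to each vertex as a measurable function of the isomorphism type of a ball of fixed radius around it. The ball is marked with its couplings and with iid uniform vertex labels. One label encodes as many independent uniform variables as we need.

We always require that, on every graph and for all couplings, the law of the output is invariant under the global spin flip. Independent fair spins are an example. For a rule $\mathsf R$, let $\mathbb P_{\mathsf R}$ be the resulting invariant law of $(J,X)$ on $G$.

Now let $G$ be sofic, with approximating graphs $G_N=(V_N,E_N)$, and let the couplings be standard Gaussian. Run $\mathsf R$ on $G_N$ and define

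$$\Phi(\mathsf R)=\limsup_{N\to\infty}\frac1N\Big\{\beta\,\mathbb E\sum_{e\in E_N}J_eX_e+H(X\mid J)\Big\},\qquad\Phi^*=\sup_{\mathsf R}\Phi(\mathsf R).$$

Here $H$ is Shannon entropy. Clearly $\Phi^*<\infty$.

Fix $t\ge1$ and $s\in[0,1]$, and put $B=\mathsf B(r,t)$. Let $J_B$ denote the couplings of the edges meeting $B$, and $\partial B$ the outer vertex boundary. Let $Z_B(J,X)$ be the normalizing constant of $\gamma_B$, with the energy summed over the edges meeting $B$.

Obtain $J'$ from $J$ by choosing a uniform edge $e\ni r$ and setting

$$J'_e=\sqrt{1-s}\,J_e+\sqrt s\,W,\tag{4}$$

where $W$ is an independent standard Gaussian. Define

$$D_t(\mathbb P)=\mathbb E\log\frac{\mathbb P(X_B\mid X_{\partial B},J_B)}{\gamma_B(X_B)}\ \ge0,\qquad A_{t,s}(\mathbb P)=\mathbb E\log\frac{Z_B(J',X)}{Z_B(J,X)} .$$

**Lemma 3.4.** *Let $p_t=1/|\mathsf B(r,2t+1)|$. Every local rule satisfies*

$$\Phi(\mathsf R)+p_t\big[D_t(\mathbb P_{\mathsf R})+A_{t,s}(\mathbb P_{\mathsf R})\big]\le\Phi^* .$$

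*Proof.* We build a competing rule. Let $X$ be the output of $\mathsf R$ for couplings $J$. Using fresh randomness, do the following.

- Select each non-isolated vertex whose fresh label is the smallest in its ball of radius $2t+1$. The *blocks* $B_i=\mathsf B(i,t)$ around selected vertices are disjoint, and no edge meets two of them.
- Choose a uniform edge at each selected vertex and modify its coupling as in (4). Call the new couplings $J'$.
- Resample the blocks independently from $\gamma_{B_i}$ with couplings $J'$, keeping the other spins. Call the result $X'$.

Let $\mathcal S$ record the selected vertices and chosen edges. Given $\mathcal S$, the pair $(J,J')$ is exchangeable, and each member is iid standard Gaussian. We may therefore take $J'$ as the input and generate $J$ from it by (4). In this way $X'$ is the output of a local rule $\mathsf R'$ for the couplings $J'$. Each step preserves flip symmetry.

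We compare the two rules on $G_N$. Let $X_{\rm out}$ denote the spins outside the blocks. Given $J$, the configuration $X$ is independent of $(\mathcal S,J')$. Subadditivity, and the fact that conditioning reduces entropy, give

$$H(X\mid J)\le H(X_{\rm out}\mid J,\mathcal S)+\sum_i\mathbb P\{i\text{ selected}\}\,H(X_{B_i}\mid X_{\partial B_i},J_{B_i}).$$

Write $\gamma'_{B_i}$ for the law used in the resampling. Then

$$H(X'\mid J')\ge H(X'\mid J,J',\mathcal S)=H(X_{\rm out}\mid J,\mathcal S)+\mathbb E\sum_{i\text{ selected}}H(\gamma'_{B_i}).$$

Edges that meet no block contribute equally to the two energies. For a given block, add its entropy term to $\beta$ times the expected energy of the edges meeting it. Before the update, the sum is $\mathbb E\log Z_{B_i}(J,X)-D^{(i)}$, where $D^{(i)}\geq0$ is the analogue of $D_t$ at $i$. After the update, it is $\mathbb E\log Z_{B_i}(J',X)$.

The expression in braces defining $\Phi$ therefore increases by at least

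$$\sum_i\mathbb P\{i\text{ selected}\}\big(D^{(i)}+A^{(i)}\big),$$

where $A^{(i)}$ is the analogue of $A_{t,s}$ at $i$. Each summand is determined by a ball of bounded radius. For all but $o(N)$ vertices it equals $p_t[D_t(\mathbb P_{\mathsf R})+A_{t,s}(\mathbb P_{\mathsf R})]$. The other summands are bounded below by a constant, because $|A^{(i)}|\le\beta\,\mathbb E|J'_e-J_e|$.

The lemma follows from $\Phi(\mathsf R')\le\Phi^*$. ∎

*Proof of Theorem 1.2.* Choose rules with $\Phi(\mathsf R_n)\to\Phi^*$, and write $\mathbb P_n=\mathbb P_{\mathsf R_n}$. After passing to a subsequence, $\mathbb P_n$ converges weakly to an invariant law $\mathbb P$, under which $J$ is iid standard Gaussian. We verify the hypotheses of Proposition 3.3, with $\lambda=\rho$.

*Gibbs property.* Lemma 3.4 with $s=0$ gives $D_t(\mathbb P_n)\to0$ for each $t$. Let $f$ be a bounded continuous function of $(X_{B\cup\partial B},J_B)$. Pinsker's inequality gives $\mathbb E_nf-\mathbb E_n\gamma_Bf\to0$. Since $\gamma_Bf$ is also bounded and continuous, $\mathbb Ef=\mathbb E\gamma_Bf$ under $\mathbb P$.

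Now let $\Lambda$ be finite and let $f$ be any bounded continuous local function of $(J,X)$. For large $t$,
$$\mathbb E\gamma_\Lambda f=\mathbb E\gamma_B\gamma_\Lambda f=\mathbb E\gamma_Bf=\mathbb Ef .$$
Hence $\mu_J$ is almost surely Gibbs.

*Frozen edges.* Since $D_t\ge0$, Lemma 3.4 gives $\limsup_nA_{t,s}(\mathbb P_n)\le0$. The integrand is continuous and bounded in absolute value by $\beta|J'_e-J_e|$. Thus $A_{t,s}(\mathbb P)\le0$.

View $\log Z_B$ as a function $\varphi$ of $J_e$, with all other variables fixed. Its first three derivatives are bounded, and
$$\varphi'=\beta\,\gamma_BX_e,\qquad\varphi''=\beta^2\big[1-(\gamma_BX_e)^2\big].$$
Taylor expansion in (4) gives

$$0\ge\lim_{s\downarrow0}\frac{2A_{t,s}(\mathbb P)}s=\frac1d\sum_{e\ni r}\mathbb E\big[\varphi''(J_e)-J_e\varphi'(J_e)\big].$$

By the Gibbs property, this reads

$$\frac\beta d\sum_{e\ni r}\mathbb E\big[1-(\gamma_BX_e)^2\big]\le\frac1d\sum_{e\ni r}\mathbb E\,J_eX_e .\tag{5}$$

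Under $\mathbb P_n$, the right side is the limit of $|E_N|^{-1}\mathbb E\sum_eJ_eX_e$ for the same rule run on $G_N$. It is at most $u_d$ by Lemma 2.1(c). This bound passes to $\mathbb P$ by uniform integrability. Letting $t\to\infty$ in (5) gives $v(\mathbb P)\le u_d/\beta$.

*Overlap.* Given $J$, the spins produced by $\mathsf R_n$ have mean zero and are independent at large distance. So $K_{\mathbb P_n}$ has finite range. It is invariant and positive semidefinite, with unit diagonal. Lemma 2.3 with $A=L^k$ gives (3) for $\mathbb P_n$, with $\lambda=\rho$.

The conditional means $\mathbb E_n[X_rX_j\mid J]$ are bounded by one. Testing against continuous local functions of $J$ shows that they converge weakly in $L^2$ to $\mu_J(X_rX_j)$. The norm is weakly lower semicontinuous, so
$$K_{\mathbb P}(r,j)\le\liminf_nK_{\mathbb P_n}(r,j).$$
Hence (3) holds for $\mathbb P$, and Proposition 3.3 completes the proof. ∎

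## 4 Three further applications

### 4.1 Periodic boundary conditions

Here disorder chaos takes the place of locality. We include the short argument for chaos, which is that of [Ch23, CKS24].

*Proof of Theorem 1.3.* The lifted laws are invariant, since the subgroups are normal. On any fixed ball and for large $N$, their couplings are iid and their spins satisfy the Gibbs conditions. So every limit point $\mathbb P$ is an invariant state.

Lemma 2.1(b),(c) and transitivity give
$$\frac1d\sum_{e\ni r}\mathbb E[1-\langle X_e\rangle^2]\le u_d/\beta\quad\text{on }G_N .$$
By Jensen's inequality, the same bound holds with $\langle(\gamma_{\mathsf B(r,t)}X_e)^2\rangle$ in place of $\langle X_e\rangle^2$. Letting $N\to\infty$ and then $t\to\infty$ gives $v(\mathbb P)\le u_d/\beta$.

To prove (3), expand in normalized Hermite polynomials:
$$\langle X_iX_j\rangle=\sum_{n\in\mathbb N^{E_N}}c^N_{ij}(n)\,h_n(J).$$
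Let $i\ne j$, and reverse the signs of all couplings at one vertex. This changes the sign of $\langle X_iX_j\rangle$ if the vertex is $i$ or $j$, and otherwise leaves it unchanged. So $c^N_{ij}(n)\neq0$ only if the edges with odd $n_e$ form a subgraph whose odd-degree vertices are exactly $i$ and $j$. Such a subgraph contains a path from $i$ to $j$. Therefore $|n|=\sum_en_e\ge\mathrm{dist}(i,j)$.

For $\zeta\in(0,1)$ it follows that

$$K_N^\zeta(i,j):=\sum_n\zeta^{|n|}c_{ij}^N(n)^2\le\zeta^{\mathrm{dist}(i,j)}.$$

This kernel equals $\mathbb E\,Q_iQ_j$ for two replicas whose Gaussian couplings have correlation $\zeta$. So it is positive semidefinite with unit diagonal.

The lazy walk on $G_N$ satisfies $L_N^k\preceq(\frac{1+\lambda}2)^kI+N^{-1}\mathbf 1\mathbf 1^{\mathsf T}$. By transitivity,

$$\sum_jL_N^k(r,j)K_N^\zeta(r,j)=\frac1N\mathrm{Tr}(L_N^kK_N^\zeta)\le\Big(\frac{1+\lambda}2\Big)^k+\frac1{N^2}\sum_{i,j}\zeta^{\mathrm{dist}(i,j)}.$$

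The last term tends to zero because degrees are bounded.

For each fixed $j$ and finitely supported $n$, the coefficient $c^N_{rj}(n)=\mathbb E[\langle X_rX_j\rangle h_n(J)]$ converges along the chosen subsequence. Its limit is the corresponding coefficient of $\mu_J(X_rX_j)$. Fatou's lemma, followed by $\zeta\uparrow1$, gives (3). Now apply Proposition 3.3. ∎

### 4.2 General unimodular graphs

*Proof of Theorem 1.4.* (a) Uniqueness is an invariant event, so it has probability zero or one. Suppose it has probability one. The unique measure $\mu_J$ then defines an invariant state. It is pure and flip-symmetric, so $q(\mathbb P)=0$. It is also the limit of the measures (1) on growing balls, so $v(\mathbb P)\le\delta(\beta)$ by Lemma 2.1(a). Proposition 3.1 now gives $\delta(\beta)\ge1-\rho$, a contradiction.

(b) Take a sequence of local rules along which $\frac12\sum_{e\ni r}\mathbb E\,J_eX_e$, computed directly on $G$, tends to its supremum. Let $g_t\ge0$ be the largest increase of $\sum_eJ_ex_e$ obtainable by changing the spins in $\mathsf B(r,t)$.

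Select blocks as in Lemma 3.4. Replace the spins in each block by a uniformly chosen maximizer given the boundary. This defines a local rule, and by (2) it increases the objective by $p_t\mathbb E\,g_t$. Hence $\mathbb E\,g_t\to0$ along the sequence. Since $g_t$ is continuous and nonnegative, any weak limit $\mathbb P$ has $g_t=0$ almost surely for every $t$. So $\mathbb P$ is supported on ground states.

The overlap step in the proof of Theorem 1.2 uses only locality and flip symmetry, so it gives (3). Lemma 3.2 with $S=\{X^{(1)}=X^{(2)}\}$ shows that $\mathbb P(S)=\mathbb E[Q_r\mathbf 1_S]=0$. Thus $\mu_J$ is almost surely a non-atomic measure on the closed set of ground states. ∎

### 4.3 Finite graphs

*Proof of Theorem 1.5.* We assume that reconstruction is unsolvable and cut $G_N$ into bounded pieces.

Fix $\eta\in(0,1/2)$, and choose $t$ such that $q_N(t)\le\eta^3$ for large $N$. Call a vertex $i$ *good* if $\mathbb E\langle m_{i,t}^2\rangle\le\eta^2$. All but $\eta N$ vertices are good. For two replicas and a good vertex $i$, we have $\|b_{i,t}-Q_i\|_2\le\eta$. For every edge $(ij)$, Lemma 2.1(a) gives $\|Q_i-Q_j\|_2^2\le2\delta(\beta)$.

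By Lemma 2.2, the positive semidefinite matrix $K(i,j)=\mathbb E\langle b_{i,t}b_{j,t}\rangle$ has range at most $2t+1$. Its norm is therefore at most a constant $C=C(t,\Delta)$. Choose a polynomial $p$ with $|p(x)-\sqrt x|\le\eta$ on $[0,C]$, and let $\phi_i$ be the $i$-th column of $p(K)$.

The vector $\phi_i$ is supported within a distance $R$ of $i$, where $R$ does not depend on $N$. It is within $\eta$ of the $i$-th column of $K^{1/2}$, and those columns have Gram matrix $K$. So for adjacent good vertices,

$$\|\phi_i\|_2\ge1-2\eta,\qquad\|\phi_i-\phi_j\|_2\le\sqrt{2\delta(\beta)}+4\eta .$$

We round these vectors by correlated sampling [KT02]. Take a unit-rate Poisson process of points $(z,h,u)\in V_N\times\mathbb R_+\times\mathbb R_+$. Assign to each good $i$ the first coordinate of the point with smallest $u$ among those satisfying $h<\phi_i(z)^2$.

Consider two good vertices $i,j$ and the first point eligible for at least one of them. If it is eligible for both, they receive the same assignment. So the probability that their assignments differ is at most

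$$\frac{\sum_z|\phi_i(z)^2-\phi_j(z)^2|}{\sum_z\max\{\phi_i(z)^2,\phi_j(z)^2\}}\le\frac{2\|\phi_i-\phi_j\|_2}{\max\{\|\phi_i\|_2,\|\phi_j\|_2\}} .$$

Delete all edges at vertices that are not good, and all edges whose endpoints have different assignments. Each remaining component lies in a ball of radius $R$. Counting the expected number of deleted edges gives

$$\kappa\le\Delta\eta+\Delta\,\frac{\sqrt{2\delta(\beta)}+4\eta}{1-2\eta}.$$

Letting $\eta\to0$ gives $\kappa\le\Delta\sqrt{2\delta(\beta)}$. ∎

## 5 The case of locally tree-like graphs

The main step is a comparison with a planted model, as in [AC08, CEJ18]. Here we plant only the signs of the couplings, so the graph can be deterministic.

We use Marton's inequality [BLM13, Ch. 8]. Let $\nu$ be a product measure, and suppose that changing coordinate $e$ changes $f$ by at most $c_e$. Then every probability measure $\nu'$ satisfies

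$$|\nu'(f)-\nu(f)|^2\le\tfrac12\,D(\nu'\|\nu)\sum_ec_e^2,\tag{6}$$

where $D$ is relative entropy.

Let $\mathbb Q$ be the joint law of $(J,X)$ under (1) on $G_N$. Under the *planted law* $\mathbb P^*$, the spins are iid uniform. Given the spins, the couplings are independent, and $J_e$ has density $1+X_e\tanh\beta J_e$ with respect to its original law. The symmetry of that law makes this a probability density. Three facts follow directly.

- Both laws give $X$ the conditional distribution (1) given $J$.
- Both give $|J|=\{|J_e|\}$ the same distribution.
- On a ball that is a tree, $\mathbb P^*$ gives iid couplings and the free measure.

In particular, $N^{-1}\sum_i\mathbb E^*m_{i,t}^2\to q_T(t)$.

**Lemma 5.1.** *If $q_T(t)\to0$ as $t\to\infty$, then $D(\mathbb Q\|\mathbb P^*)=o(N)$.*

*Proof.* Both relative entropies between $\mathbb Q$ and $\mathbb P^*$ equal those between their $J$-marginals. Condition on $|J|$, assigning an independent fair sign to any zero coupling. Reveal the signs one at a time.

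A sign with mean $y$ has relative entropy at most $y^2$ from a fair sign. By the chain rule and Jensen's inequality,

$$D(\mathbb P^*\|\mathbb Q)\le\sum_e\mathbb E^*\Big[\mathbb E^*\big[X_e\,\big|\,|J|,\ \text{signs off }e\big]^2\Big].$$

Let $e=(ij)$, and suppose $\mathsf B(i,t+1)$ is a tree. Condition further on all spins outside the $t$-ball around $i$ in $G_N-e$. This can only increase the summand, and it reveals $X_j$. The conditional mean of $X_i$ now depends only on couplings and on spins at distance $t+1$ from $i$. Its mean square is therefore at most $\mathbb E^*m_{i,t}^2$.

It follows that $D(\mathbb P^*\|\mathbb Q)\le\Delta N(q_T(t)+o(1))$ for every $t$. Hence $D(\mathbb P^*\|\mathbb Q)=o(N)$.

To reverse the direction, let
$$f=\log\frac{d\mathbb P^*}{d\mathbb Q}=\log\Big[2^{-N}\sum_x\prod_e(1+x_e\tanh\beta J_e)\Big].$$
Changing the sign of $J_e$ changes $f$ by at most $2\beta|J_e|$. Apply (6) conditionally on $|J|$, and then use Cauchy–Schwarz:

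$$D(\mathbb Q\|\mathbb P^*)\le\mathbb E^*f-\mathbb E_{\mathbb Q}f\le\Big(2\beta^2|E_N|\,\mathbb E[J_e^2]\,D(\mathbb P^*\|\mathbb Q)\Big)^{1/2}=o(N).\qquad∎$$

*Proof of Theorem 1.6.* Suppose first that $q_T(t)\to0$. Reversing one spin together with its incident couplings leaves $\sum_im_{i,t}^2$ unchanged. So this sum is a function of $|J|$ and the variables $\mathrm{sgn}(J_e)X_e$. Under $\mathbb P^*$, these variables are independent given $|J|$, and changing one of them changes the sum by at most $C(t,\Delta)$.

Lemma 5.1 and (6) show that the means of the sum under $\mathbb Q$ and $\mathbb P^*$ differ by $o(N)$. Thus $q_N(t)\to q_T(t)$ for every $t$, and reconstruction is unsolvable.

Conversely, suppose reconstruction on $\{G_N\}$ is unsolvable. Fix $s$ and choose a uniform root $r$. For fixed $t$, the ball $\mathsf B(r,t+s+2)$ is a tree with probability $1-o(1)$. Let $\nu$ be the conditional law given the spins outside $\mathsf B(r,t+s+1)$.

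For $i\in\mathsf B(r,s+1)$, Jensen's inequality gives $\langle\nu(X_i)^2\rangle\le\langle m_{i,t}^2\rangle$. Since degrees are bounded, all these magnetizations tend to zero in probability as $N\to\infty$ and then $t\to\infty$.

For an edge $e=(ij)$ of this smaller ball, let $\tanh h_{i\to j}$ be the mean of $X_i$ under $\nu$ with $e$ removed. Because the region is a tree,

$$\operatorname{atanh}\nu(X_i)=h_{i\to j}+\operatorname{atanh}\big(\tanh(\beta J_e)\tanh h_{j\to i}\big).$$

The last term has absolute value at most $|\tanh\beta J_e|\,|h_{j\to i}|$. Combining this with the identity for $j$ gives

$$\big(1-|\tanh\beta J_e|\big)\big(|h_{i\to j}|+|h_{j\to i}|\big)\le|\operatorname{atanh}\nu(X_i)|+|\operatorname{atanh}\nu(X_j)| .$$

So the fields $h_{i\to j}$ also tend to zero in probability. The marginal of $\nu$ on $\mathsf B(r,s+1)$ is the free measure tilted by these fields at its outer leaves. It therefore approaches the free measure in total variation.

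Since $m_{r,s}^2$ is a bounded function of the spins and couplings in that ball, $q_N(s)\to q_T(s)$. Letting $s\to\infty$ gives $q_T(s)\to0$. ∎
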